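# On the Gersten conjecture for Witt rings over a dyadic base

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $R$ be a regular local ring with fraction field $K$, and let $W(R)$ be its Witt ring of symmetric bilinear forms. We do not assume that $2$ is invertible. We prove the Gersten conjecture for $W(R)$ whenever $R$ is geometrically regular over a field or a discrete valuation ring. This includes all regular local rings of characteristic $2$ and all unramified ones of mixed characteristic $(0,2)$. For ramified rings in which the divisor of $2$ has strict normal crossing support, we prove injectivity of $W(R)\to W(K)$ up to dimension four and purity up to dimension five. In the last part, we extend Kato's theorem on the powers of the fundamental ideal from fields to regular local rings of characteristic $2$.

## 1. Introduction

Let $R$ be a regular local ring of dimension $d$, with maximal ideal $\mathfrak m$ and fraction field $K$. Let $W(R)$ be the Witt ring of non-degenerate symmetric bilinear forms over $R$ modulo metabolic forms [Kn77]. For a prime $\mathfrak p$ of height $c$, set $\omega_{\mathfrak p}:=\operatorname{Ext}^c_{R_{\mathfrak p}}(k(\mathfrak p),R_{\mathfrak p})$. This paper concerns the *Gersten–Witt complex*

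$$0\to W(R)\to W(K)\to\bigoplus_{\operatorname{ht}\mathfrak p=1}W(k(\mathfrak p),\omega_{\mathfrak p})\to\cdots\to W(k(\mathfrak m),\omega_{\mathfrak m})\to0.\tag{1.1}$$

The Gersten conjecture for Witt rings, which goes back to Knebusch and Pardon [Pd82], asserts that (1.1) is exact. Exactness at $W(R)$ is called *injectivity*. Exactness at $W(K)$ is called *purity*: a class which comes from $W(R_{\mathfrak p})$ for every height one prime $\mathfrak p$ should come from $W(R)$.

When $2$ is invertible, the problem has a long history. Ojanguren [Oj80] proved injectivity for local rings of smooth varieties, and Ojanguren–Panin [OP99] proved purity for rings containing a field. The full conjecture was proved by Balmer–Walter [BW02] for $d\le4$, by Balmer–Gille–Panin–Walter [BGPW02] for rings containing a field, and by Jacobson [Ja18] and Gille–Panin [GP] in the unramified case.

When $2$ is not invertible, two of the usual tools are lost. The isometry group of a bilinear form is no longer reductive, so the Grothendieck–Serre conjecture does not apply; see Example 3.1. The theory of triangular Witt groups is also unavailable. The work of Calmès et al. [C+I, C+II, C+III] and of Calmès–Harpaz–Nardin [CHN] supplies localization and dévissage for *homotopy symmetric* forms on complexes. However, the comparison with classical forms in [C+III] holds in a range of degrees that depends on $d$, and for large $d$ this range excludes the Witt ring.

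### 1.1. Assumptions on the ring $R$

We use two conditions.

- **(G)** There is a flat homomorphism $\mathcal O\to R$ with geometrically regular fibres, where $\mathcal O$ is a field or a discrete valuation ring.
- **(N)** Either $2=0$ in $R$, or $2=u\,x_1^{e_1}\cdots x_r^{e_r}$, where $u$ is a unit, $r\ge0$, $e_i\geq1$, and $x_1,\dots,x_r$ belong to a regular system of parameters.

Condition (G) holds if $R$ contains a field, or if its residue characteristic $p$ does not lie in $\mathfrak m^2$. It also holds for local rings of smooth schemes over any Dedekind domain, however ramified at $2$.

Condition (G) implies (N). Indeed, if $2$ is neither zero nor a unit in $R$, then a uniformizer of $\mathcal O$ is a regular parameter of $R$, and $2$ is a unit times a power of it.

### 1.2. Statement of the main results

**Theorem 1.1.** *If $R$ satisfies* (G), *then the complex* (1.1) *is exact. In particular, $W(R)\to W(K)$ is injective, and*
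$$W(R)=\bigcap_{\operatorname{ht}\mathfrak p=1}W(R_{\mathfrak p})\quad\text{inside }W(K).$$

**Theorem 1.2.** *Suppose that $R$ satisfies* (N).

1. *If $d\le4$, then $W(R)\to W(K)$ is injective.*
2. *If $d\le5$, then its image is $\bigcap_{\operatorname{ht}\mathfrak p=1}W(R_{\mathfrak p})$.*

Let $I(R)\subset W(R)$ be the ideal of forms of even rank. In characteristic $2$, let $\nu_n(R)\subset\Omega^n_R$ be the subgroup generated by the forms $d\log u_1\wedge\cdots\wedge d\log u_n$ with $u_i\in R^\times$.

**Theorem 1.3.** *Let $R$ be a regular local ring of characteristic $2$. Then $I^n(R)=W(R)\cap I^n(K)$ for all $n$, and there is an isomorphism*
$$I^n(R)/I^{n+1}(R)\xrightarrow{\ \sim\ }\nu_n(R),\qquad\prod_i\langle1,u_i\rangle\longmapsto d\log u_1\wedge\cdots\wedge d\log u_n.$$

We make no claim about ramified rings beyond those covered by Theorems 1.1 and 1.2.

### 1.3. An outline of the proof

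The first step, in Section 4, identifies $W(R)$ with the homotopy symmetric group $L_0(R)$ and shows that $L_{-1}(R)=0$. The obstruction to making a form on a complex classical is a map to a truncated Tate construction. By the flatness of Frobenius, this target has small Tor-amplitude, whatever the dimension of $R$. A single algebraic surgery then removes the obstruction.

The second step, in Section 5, treats smooth local rings. We fibre the scheme in curves and show by an explicit Lagrangian that a class supported in codimension $c+1\ge2$ dies in codimension $c$. In mixed characteristic the fibration we use is not available for supports of codimension one. These supports are handled instead by the vanishing of $L_{-1}(R)$ and of the odd $L$-groups of fields.

A limit argument then gives Theorem 1.1. For Theorem 1.2, we apply Theorem 1.1 in characteristic $2$ to the strata of the special fibre.

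### 1.4. Related results and methods

Several ingredients are adapted from earlier work. The fibration argument is Quillen's [Qu73], and its use for Witt groups is close to the zero theorem of Gille–Hornbostel [GH05]. The presentation lemma in mixed characteristic is due to Česnavičius [Če22]. Minimal complexes were used by Balmer [Ba01] to study odd Witt groups of local rings. The limit argument is Panin's [Pa03], the spectral sequence argument follows [BW02], and the deduction of Theorem 1.3 follows Kerz–Müller-Stach [KM07].

Over a field, Proposition 5.2 can also be obtained from [CHN] and the formalism of [CHK97]. That proposition concerns only forms on complexes. The passage to $W(R)$ is the content of Section 4.

### Notation and conventions

Rings are commutative. Perfect complexes are graded homologically, and Gersten complexes cohomologically. A perfect complex *lies in degrees* $\ge a$ (or $\le a$) if it is represented by a bounded complex of finite projective modules in those degrees.

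| Symbol | Meaning |
|---|---|
| $\hom$, $DP$ | mapping spectrum, and the dual $\hom_A(P,A)$ |
| $Q$, $Q^g$ | homotopy symmetric and genuine symmetric structures |
| $L_n(A;Z)$ | homotopy symmetric $L$-group with supports in $Z$ |
| $C_j(A)$ | the $j$-th Gersten complex |
| (A1)–(A5) | the results recalled in the appendix |

# Part I. The Witt groups

## 2. Towards the Gersten–Witt complex

In this section $A$ is a regular Noetherian ring of finite dimension.

### 2.1. Forms with supports

For a perfect complex $P$, set $Q(P):=\hom_A(P\otimes_AP,A)^{hC_2}$. Let $Z\subset\operatorname{Spec}A$ be closed. The group $L_n(A;Z)$ consists of cobordism classes of pairs $(P,q)$, where $P$ is acyclic outside $Z$ and $q\in\pi_nQ(P)$ induces an equivalence $P\simeq DP[-n]$. We omit $Z$ when it is all of $\operatorname{Spec}A$.

Homotopy fixed points commute with filtered colimits of uniformly bounded above spectra. Hence a pair $(P,q)$ over a local ring of $A$ spreads out to an open neighbourhood.

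### 2.2. Transfers

Let $A\to B$ be a homomorphism of regular rings, and let $Y\subset\operatorname{Spec}B$ be a closed subscheme which is finite over $A$. A perfect $B$-complex supported on $Y$ is perfect over $A$. Suppose given an $A$-linear map $\tau\colon R\Gamma_Y(B)[s]\to A$ which induces an equivalence

$$\hom_B(P,B[s])\xrightarrow{\ \sim\ }\hom_A(P,A)\tag{2.1}$$

for every such complex $P$. Restricting scalars and composing forms with $\tau$ is then a Poincaré functor. It gives a *transfer* $L_n(B;Y)\to L_{n+s}(A)$, compatible with supports and with localization on $A$.

For example, take $B=A/f$ with $f$ a non-zero-divisor, and let $\tau\colon B[-1]\to A$ be the boundary map. We denote this transfer by $i_*$. It lowers $n$ by one.

### 2.3. The complex

Let $F^c_n$ be the colimit of the groups $L_n(A;Z)$ over all $Z$ of codimension $\ge c$. For a fixed such $Z$, apply (A3) to all $f$ lying outside the height $c$ primes in $Z$. By prime avoidance, the sets $Z\cap V(f)$ are cofinal among the closed subsets of $Z$ of codimension $\ge c+1$ in $\operatorname{Spec}A$. Passing to the colimit over $f$ and then over $Z$, and using (A4), we get exact sequences

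$$\cdots\to F^{c+1}_n\to F^c_n\to\bigoplus_{\operatorname{ht}\mathfrak p=c}L_{n+c}(k(\mathfrak p),\omega_{\mathfrak p})\to F^{c+1}_{n-1}\to\cdots.\tag{2.2}$$

These form an exact couple. The rows of its first page are complexes $C_j(A)$ with
$$C_j^c(A)=\bigoplus_{\operatorname{ht}\mathfrak p=c}L_j(k(\mathfrak p),\omega_{\mathfrak p}).$$

As in [BW02], the complex (1.1) is defined to be $C_0(R)$, augmented through $W(R)\to L_0(R)$. Its first differential is the sum of the classical second residue maps, by (A5). The kernel of the second residue at $\mathfrak p$ is $W(R_{\mathfrak p})$ [MH73, Chapter IV].

By (A5), we also have:

- $C_j=0$ for odd $j$, and $C_{j+4}\simeq C_j$;
- $C_2$ has terms only at primes containing $2$;
- $C_2\simeq C_0$ if $2=0$ in $A$.

**Lemma 2.1.** *Let $f$ be a non-zero-divisor such that $A/f$ is regular. There is an exact sequence of complexes*
$$0\to C_j(A/f)[-1]\to C_j(A)\to C_j(A[1/f])\to0.$$

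*Proof.* The transfer $i_*$ and restriction to $A[1/f]$ induce maps of exact couples. At a prime $\mathfrak p$ containing $f$, extend $f$ to a regular system of parameters of $A_{\mathfrak p}$. The isomorphism (A4) for $A_{\mathfrak p}$ is the composite of the one for $A_{\mathfrak p}/f$ with $i_*$. So $i_*$ identifies $C_j(A/f)[-1]$ with the terms of $C_j(A)$ at primes containing $f$. ∎

## 3. Examples and remarks

**Example 3.1.** Let $R=\mathbb F_2[x,y]_{(x,y)}$, and let $b$ have Gram matrix
$$\begin{pmatrix}y^2&1\\1&x^2\end{pmatrix}.$$
For $v=(s,t)$ we have $b(v,v)=(ys+xt)^2$. Thus $b_K\simeq\langle1,1\rangle$, which is metabolic. Over $R$, every isotropic vector is a multiple of $(x,y)$, so $b$ is not metabolic. The analogue of the Grothendieck–Serre conjecture therefore fails for bilinear forms, and Theorem 1.1 is necessarily a stable statement.

**Example 3.2.** For $2\le r\le d$, the semistable ring $\mathbb Z_2[[x_1,\dots,x_d]]/(2-x_1\cdots x_r)$ satisfies (N). It does not satisfy (G), since its special fibre is reducible.

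**Remark 3.3.** When $2$ is invertible, the row $C_2$ is zero. In general it is not. For instance, (2.2) gives $L_1(\mathbb Z_{(2)})\simeq W(\mathbb F_2)$. So the odd groups of a dyadic local ring need not all vanish, and it matters below that we only need $L_{-1}$.

# Part II. Exactness

## 4. Forms on complexes and forms on modules

In this section $R$ is a regular local ring satisfying (N). Set $N:=\tau_{\le-1}R^{tC_2}$. By (A2), there is a fibre sequence

$$Q^g(P)\to Q(P)\xrightarrow{\ w\ }\hom_R(P,N).\tag{4.1}$$

**Lemma 4.1.** *Every map from a perfect complex $P$ to $N$ factors through a perfect complex lying in degrees $\le-1$.*

*Proof.* We first check that $\pi_iN$ has flat dimension at most $-1-i$ for every $i\le-1$. Recall that $r\in R$ acts on these groups as multiplication by $r^2$.

If $2=0$, each of them is the Frobenius push-forward of $R$. This is flat, since Frobenius is flat on a regular ring [Ku69].

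Otherwise $\pi_iN=0$ for odd $i$, and $\pi_iN=R/2$ for even $i\le-2$. By (N), the ring $R/2$ has a finite filtration by ideals with quotients $R/x_j$. With the twisted action, such a quotient is the Frobenius push-forward of the regular $\mathbb F_2$-algebra $R/x_j$. It is flat over $R/x_j$, and so has flat dimension at most one over $R$. This proves the bound.

The given map factors through $\tau_{\ge-s}N$ for some $s$. By the bound, this complex has Tor-amplitude in $[-s,-1]$. Truncating a free resolution, we represent it by a complex $N'$ in those degrees, with $N'_{-1}$ flat and all other terms free. Represent our map by a chain map $\varphi\colon P\to N'$.

The component $\varphi_{-1}$ factors through the finitely presented module $\operatorname{coker}(P_0\to P_{-1})$. By Lazard's theorem, the map from this cokernel to $N'_{-1}$ factors through a finite free module $Y_{-1}$. For $i<-1$, choose successively a finite free summand $Y_i\subset N'_i$ containing $\varphi(P_i)$ and the image of $Y_{i+1}$. Then $Y$ is a complex through which $\varphi$ factors. ∎

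**Lemma 4.2.** *Let $(\mathcal C,\mathcal Q)$ be a Poincaré category with duality $\mathbb D$, and let $w\colon\mathcal Q\to\Lambda$ be a map to an exact functor. Let $(X,q)$ be a Poincaré object, and let $a\colon X\to Y$ be a morphism such that $w(q)\in a^*\pi_0\Lambda(Y)$. Suppose that*
$$\pi_0\mathcal Q(\mathbb DY)=0\quad\text{and}\quad\pi_0\Lambda((\mathbb DY)[1])=0.$$
*Then $(X,q)$ is cobordant to a Poincaré object $(X',q')$ with $w(q')=0$.*

*Proof.* The first vanishing allows us to perform surgery along the dual of $a$, as in (A1). Set $F:=\operatorname{fib}(a)$. We obtain $(X',q')$ and a fibre sequence $\mathbb DY\to F\to X'$, such that $q$ and $q'$ agree on $F$. The class $w(q)$ vanishes on $F$, and hence so does $w(q')$. Thus $w(q')$ comes from $\pi_0\Lambda((\mathbb DY)[1])$, which is zero. ∎

**Proposition 4.3.** *The map $W(R)\to L_0(R)$ is an isomorphism, and $L_{-1}(R)=0$.*

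*Proof.* Write $L^g_n(R)$ for the $L$-groups of $Q^g$, so that $L_0^g(R)=W(R)$ by (A2). If $E$ lies in degrees $\ge1$, then $DE$ lies in degrees $\le-1$. Consequently

$$\pi_iQ(E)=0=\pi_i\hom(E,N)\qquad\text{for }i\ge-1.\tag{4.2}$$

*Step 1: The map $L^g_n(R)\to L_n(R)$ is onto for $n=0,-1$.* Let $(P,q)$ represent a class in $L_n(R)$. By Lemma 4.1, the map $w(q)\colon P\to N[-n]$ factors through a complex $Y$ lying in degrees $\le-1-n$. Its dual $E=DY[-n]$ lies in degrees $\ge1$.

Apply Lemma 4.2 with $\mathcal Q=Q[-n]$ and $\Lambda=\hom(-,N)[-n]$. The two groups that must vanish are $\pi_nQ(E)$ and $\pi_{n+1}\hom(E,N)$, and they do so by (4.2). After a cobordism, $q$ therefore lifts to $Q^g$ by (4.1).

*Step 2: The map $L^g_0(R)\to L_0(R)$ is injective.* Let $(P,q)$ be a Poincaré object for $Q^g$ which has a Lagrangian $M\to P$ for $Q$. On the category of arrows, set
$$\mathcal Q(M\to P):=\operatorname{fib}\bigl(Q^g(P)\to Q(M)\bigr).$$
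By (4.1), there is a map
$$w\colon\mathcal Q(M\to P)\to\Lambda(M\to P):=\hom(M,N)[-1]$$
whose fibre is the metabolic structure $\operatorname{fib}(Q^g(P)\to Q^g(M))$. Since $\Lambda$ is exact, $\mathcal Q$ is a Poincaré structure with the duality described in (A1). Our data define a Poincaré object for $\mathcal Q$.

The image of its form under $w$ is a map $M\to N[-1]$. By Lemma 4.1, this factors through a complex $Y$ lying in degrees $\le-2$. We thus have a morphism of arrows
$$(M\to P)\longrightarrow(Y\to0).$$
The dual of the target is $(E\to0)$, where $E=DY[-1]$ lies in degrees $\ge1$. The two groups in Lemma 4.2 are now $\pi_1Q(E)$ and $\pi_2\hom(E,N)$, which vanish by (4.2).

We obtain a cobordant object $M'\to P'$ which lifts to a Lagrangian for $Q^g$. Evaluation at the target is a Poincaré functor from $\mathcal Q$ to $Q^g$. Hence $[P]=[P']=0$ in $L_0^g(R)$.

*Step 3: The group $L^g_{-1}(R)$ is zero.* Represent a class by $(P,q)$, with $P$ a minimal complex of free modules. Let $M\subset P$ be the subcomplex of terms in degrees $\le0$. In the fibre sequence
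$$(DM\otimes DM)_{hC_2}\to Q^g(M)\to\hom(M,\tau_{\ge0}R^{tC_2}),$$
both outer terms are connective. So $\pi_{-1}Q^g(M)=0$, and we may choose a null-homotopy of $q|_M$. It factors the composite $P\simeq DP[1]\to DM[1]$ through a map $P/M\to DM[1]$.

Reduce modulo $\mathfrak m$. All the differentials become zero, and both $P\to P/M$ and $DP[1]\to DM[1]$ become the projection onto degrees $\ge1$. Hence $P/M\to DM[1]$ is an equivalence modulo $\mathfrak m$, and therefore an equivalence. Thus $M$ is a Lagrangian. Together with Step 1, this gives $L_{-1}(R)=0$. ∎

## 5. Exactness for smooth local rings

**Lemma 5.1.** *Let $R$ be a regular local ring. Let $B$ be a smooth $R$-algebra of relative dimension one, with an $R$-algebra map $\varepsilon\colon B\to R$. Let $Y\subset\operatorname{Spec}B$ be closed and finite over $R$, with image $Z'\subset\operatorname{Spec}R$. Then*
$$\varepsilon^*\colon L_n(B;Y)\to L_n(R;Z')$$
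*is zero.*

*Proof.* Let $Y^+$ be the union of $Y$ and the section defined by $\varepsilon$. It is finite over $R$, hence semilocal. After inverting an element of $B$ which is a unit on $Y^+$, we may assume that $\Omega^1_{B/R}\simeq B$ and $\ker\varepsilon=(f)$.

Grothendieck duality gives a trace $\tau\colon R\Gamma_{Y^+}(B)[1]\to R$ satisfying (2.1). To obtain it, compactify the curve and restrict the trace of the compactification to cohomology with supports in $Y^+$. Let $p_*$ be the resulting transfer, and let $i_*$ be the transfer along $B\to B/f=R$.

The functor $p_*i_*$ is the identity on complexes. It multiplies forms by the element $u\in R$ given by
$$R=B/f\to R\Gamma_{Y^+}(B)[1]\xrightarrow{\ \tau\ }R.$$
Since $p_*i_*$ preserves non-degeneracy, $u$ is a unit.

Let $\beta=(P,q)$ be supported on $Y$. By the definition of the transfer, $i_*\varepsilon^*\beta=\beta\otimes\kappa$, where $\kappa$ is $B/f$ with the form
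$$B/f\otimes_BB/f\to B/f\to B[1].$$
The fibre sequence $B\to B/f\to B[1]$ exhibits $B\to B/f$ as a Lagrangian of $\kappa$. Hence $P\to P\otimes_BB/f$ is a Lagrangian of $\beta\otimes\kappa$, and it is supported on $Y$.

Therefore $i_*\varepsilon^*\beta=0$ in $L_{n-1}(B;Y)$. Applying $p_*$ gives $\langle u\rangle\,\varepsilon^*\beta=0$ in $L_n(R;Z')$. ∎

We use the following presentation lemma [Če22, Proposition 4.1]; over a field it goes back to [Qu73].

> Let $\mathcal O$ be a field or a discrete valuation ring. Let $X$ be a smooth affine $\mathcal O$-scheme of pure relative dimension $e>0$, let $x\in X$, and let $Z\subset X$ be closed of codimension at least two. After replacing $X$ by an affine neighbourhood of $x$, there is a smooth morphism $\pi\colon X\to S$ of relative dimension one to an affine open $S\subset\mathbb A^{e-1}_{\mathcal O}$, such that $Z$ is finite over $S$.

**Proposition 5.2.** *Let $R$ be a local ring of a smooth $\mathcal O$-scheme. For all $c\ge1$ and all $n$, the map $F^{c+1}_n\to F^c_n$ is zero.*

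*Proof.* We may assume that $d\ge2$. Write $R=\mathcal O_{X,x}$ with $X$ as above, and let $\alpha\in F^{c+1}_n$. After shrinking $X$, the class $\alpha$ comes from a class on $X$ supported on a closed set $Z$ of codimension $\ge c+1\geq2$. Choose $\pi\colon X\to S$ by the presentation lemma, and set
$$\operatorname{Spec}B:=X\times_S\operatorname{Spec}R,\qquad Y:=Z\times_S\operatorname{Spec}R.$$
The diagonal gives $\varepsilon\colon B\to R$. Pull-back from $X$ gives a class $\beta\in L_n(B;Y)$ with $\varepsilon^*\beta=\alpha$. By Lemma 5.1, $\alpha$ vanishes once its support is enlarged to the image $Z'$ of $Y$.

For $z\in Z$ we have $\dim\mathcal O_{S,\pi(z)}\ge\dim\mathcal O_{X,z}-1\ge c$. The set $Z'$ is the preimage of $\pi(Z)$ under the flat map $\operatorname{Spec}R\to S$. It therefore has codimension $\ge c$. ∎

**Theorem 5.3.** *Theorem 1.1 holds for local rings of smooth $\mathcal O$-schemes.*

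*Proof.* By Proposition 5.2, for $c\ge1$ the sequences (2.2) break into short exact sequences
$$0\to F^c_n\to C^c_{n+c}(R)\to F^{c+1}_{n-1}\to0.$$
Splicing those with $n=-c$ gives an exact sequence

$$0\to F^1_{-1}\to C^1_0(R)\to C^2_0(R)\to\cdots\to C^d_0(R)\to0.\tag{5.1}$$

Taking $c=1$ and $n=0$ gives $F^1_0\subset C^1_1(R)=0$. For $c=0$, the sequence (2.2) thus reads
$$0\to L_0(R)\to W(K)\to F^1_{-1}\to L_{-1}(R).$$
By Proposition 4.3, we have $L_0(R)=W(R)$ and $L_{-1}(R)=0$. Splicing with (5.1) proves the theorem. ∎

## 6. Exactness in the geometrically regular case

*Proof of Theorem 1.1.* We use induction on $d$, the case $d=0$ being trivial. We first choose $\mathcal O$ and a regular parameter $f$.

- If $R$ contains a field, let $\mathcal O$ be the prime field and let $f$ be any element of $\mathfrak m\setminus\mathfrak m^2$.
- Otherwise, $\mathcal O$ is a discrete valuation ring and $\mathcal O\to R$ is local. Let $f$ be a uniformizer of $\mathcal O$.

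In both cases $R/f$ satisfies (G).

By Popescu's theorem [Po86], $R$ is a filtered colimit of local rings $R_i$ of smooth $\mathcal O$-schemes, along local homomorphisms. We may assume that $f$ is defined in each $R_i$. Then $R_i/f$ is a local ring of a smooth scheme over a field. In the first case, this holds because $f$ is a regular parameter of $R_i$ and the prime field is perfect.

*Step 1: Injectivity.* The functor $W$ commutes with filtered colimits. A class in the kernel of $W(R)\to W(K)$ dies over $R[1/g]$ for some $g\ne0$. For large $i$, it therefore comes from a class in $W(R_i)$ which dies over the fraction field of $R_i$. That class is zero by Theorem 5.3.

*Step 2: The complement of $f=0$.* Write $H^c(A):=H^c(C_0(A))$. For $A=R$ or $A=R_i$, Lemma 2.1 gives an exact sequence

$$0\to H^0(A)\to H^0(A[1/f])\xrightarrow{\ \partial\ }H^0(A/f)\to H^1(A)\to H^1(A[1/f])\to\cdots.\tag{6.1}$$

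Here $\partial$ is the second residue. Thus $\partial(a+\langle f\rangle b)=\pm\bar b$ for $a,b\in W(A)$, where $\bar b$ denotes reduction modulo $f$. The map $W(A)\to W(A/f)$ is onto, since Gram matrices can be lifted. Applying Theorem 5.3 to $R_i$ and $R_i/f$, we get

$$H^0(R_i[1/f])=W(R_i)+\langle f\rangle W(R_i),\qquad H^c(R_i[1/f])=0\quad(c\ge1).\tag{6.2}$$

Let $\mathbf W$ be the Zariski sheaf associated with $W$. On $\operatorname{Spec}R_i[1/f]$, the complex $C_0$ sheafifies to a flasque resolution of $\mathbf W$, by Theorem 5.3. The same holds on $\operatorname{Spec}R[1/f]$ by induction, since its local rings satisfy (G) and have dimension less than $d$.

Comparing stalks shows that $\mathbf W$ on $\operatorname{Spec}R[1/f]$ is the colimit of the inverse images of the sheaves $\mathbf W$ on the $\operatorname{Spec}R_i[1/f]$. Sheaf cohomology commutes with such limits of affine schemes; see [Pa03]. Hence
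$$H^c(R[1/f])=\varinjlim_iH^c(R_i[1/f]).$$
In particular, (6.2) holds with $R$ in place of $R_i$.

*Step 3: Conclusion.* By induction, $H^0(R/f)=W(R/f)$ and $H^c(R/f)=0$ for $c\ge1$. So $\partial$ is onto, and (6.1) gives $H^c(R)=0$ for $c\ge1$.

Finally, let $\xi\in H^0(R)$. By Step 2, it is the image of a class $a+\langle f\rangle b$ with $a,b\in W(R_i)$. Since $\partial\xi=0$, the class $\bar b$ vanishes in $W(R/f)$. After increasing $i$, it vanishes in $W(R_i/f)$. By (6.1), the class $a+\langle f\rangle b$ then lies in $H^0(R_i)=W(R_i)$. Thus $\xi$ comes from $W(R)$. ∎

## 7. The normal crossing case

*Proof of Theorem 1.2.* By Theorem 1.1, we may assume that $d\ge1$ and $2=u\,x_1^{e_1}\cdots x_r^{e_r}$. We need two vanishing statements.

*Claim 1: $H^c(C_2(R))=0$ for $c\ge2$.*

For a non-empty subset $J\subset\{1,\dots,r\}$, let $C_J\subset C_2(R)$ be the subcomplex of terms at primes containing all $x_j$ with $j\in J$. Let $R_J$ be the quotient of $R$ by these elements. It is a regular local ring of characteristic $2$. Repeated use of Lemma 2.1 gives
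$$C_J\simeq C_2(R_J)[-|J|]\simeq C_0(R_J)[-|J|].$$
By Theorem 1.1, the cohomology of $C_J$ is concentrated in degree $|J|$.

Since $C_2(R)$ is supported on $V(x_1\cdots x_r)$, alternating sums of inclusions give a sequence
$$0\to C_{\{1,\dots,r\}}\to\cdots\to\bigoplus_{|J|=2}C_J\to\bigoplus_{|J|=1}C_J\to C_2(R)\to0.$$
It is exact, because at each prime containing $2$ it is the augmented chain complex of a simplex. The term $C_J$ contributes to the cohomology of $C_2(R)$ only in degree $|J|-(|J|-1)=1$. This proves the claim.

*Claim 2: $H^d(C_0(R))=0$.*

Let $V$ be the discrete valuation ring obtained from $R$ by killing $d-1$ regular parameters. By Lemma 2.1, $C_0(V)[1-d]$ is a subcomplex of $C_0(R)$ with the same last term. The claim follows because the second residue of $V$ is onto.

Now consider the spectral sequence of the exact couple (2.2). Its term $H^c(C_j(R))$ contributes to $L_{j-c}(R)$, and the differential on the $s$-th page changes $(c,j)$ to $(c+s,j+s-1)$. By Proposition 4.3, its edge map in degree zero is
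$$W(R)=L_0(R)\longrightarrow H^0(C_0(R))=\bigcap_{\operatorname{ht}\mathfrak p=1}W(R_{\mathfrak p}).$$

The kernel of this map is filtered by subquotients of $H^c(C_c(R))$ with $c\ge1$. If $d\le4$, only $H^2(C_2)$ and $H^4(C_4)\simeq H^4(C_0)$ can occur. They vanish by Claims 1 and 2.

The differentials leaving $H^0(C_0)$ have targets in subquotients of $H^s(C_{s-1})$ with $s\ge2$. If $d\le5$, only $H^3(C_2)$ and $H^5(C_4)\simeq H^5(C_0)$ can occur. These vanish by the same claims, so the edge map is onto. ∎

# Part III. Some applications

## 8. Grothendieck–Witt rings and the fundamental ideal

### 8.1. The Grothendieck–Witt ring

Metabolic forms are stably isometric to hyperbolic ones [Kn77]. For a local ring $A$, the Grothendieck–Witt ring is therefore $GW(A)=W(A)\times_{\mathbb Z/2}\mathbb Z$. Theorem 1.1 gives the following.

**Corollary 8.1.** *If $R$ satisfies* (G), *then $GW(R)\to GW(K)$ is injective, with image $\bigcap_{\operatorname{ht}\mathfrak p=1}GW(R_{\mathfrak p})$. In particular, two non-degenerate symmetric bilinear forms over $R$ which become isometric over $K$ are stably isometric.*

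Thus, on a smooth scheme over any field or Dedekind domain, the Zariski sheaves associated with $W$ and $GW$ are the sheaves of unramified classes. Moreover, the Gersten–Witt complex computes the cohomology of $\mathbf W$.

### 8.2. Proof of Theorem 1.3

We use two known results.

- For a field $F$ of characteristic $2$, the formula in Theorem 1.3 defines a surjection $e_n\colon I^n(F)\to\nu_n(F)$ with kernel $I^{n+1}(F)$ [Ka82].
- For a local ring $R$ of a smooth $\mathbb F_2$-scheme, every closed $n$-form fixed by the Cartier operator lies in $\nu_n(R)$; see [Mo19, §1]. Hence $\Omega^n_R\cap\nu_n(K)=\nu_n(R)$.

The Witt ring of a local ring is additively generated by forms of rank one. In characteristic $2$ we also have $\langle u,u\rangle=0$. So for $n\ge1$, the ideal $I^n(R)$ is additively generated by the products $\prod_{i=1}^n\langle1,u_i\rangle$ with $u_i\in R^\times$.

The module $\Omega_R^n$ is flat by Popescu's theorem, and so embeds in $\Omega^n_K$. Thus $e_n$ maps $I^n(R)$ onto $\nu_n(R)$. It remains to show that $J_n:=W(R)\cap I^n(K)$ equals $I^n(R)$ for $n\geq1$.

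*Step 1: The smooth case.* Suppose that $R$ is a local ring of a smooth $\mathbb F_2$-scheme, and let $\xi\in J_n$. Let $V=R_{\mathfrak p}$ for a height one prime $\mathfrak p$, with uniformizer $t$. We have
$$\langle1,ut\rangle=\langle1,u\rangle+\langle u\rangle\langle1,t\rangle,\qquad\langle1,t\rangle^2=0.$$
So we may write $\xi=a+\langle1,t\rangle b$ with $a\in I^n(V)$ and $b\in I^{n-1}(V)$.

The second residue of $\xi$ is $\bar b$, and it vanishes. Hence $\beta:=e_{n-1}(b)\in\Omega^{n-1}_V$ maps to zero in $\Omega^{n-1}_{k(\mathfrak p)}$. This means that $\beta\in t\,\Omega_V^{n-1}+dt\wedge\Omega_V^{n-2}$. Therefore
$$e_n(\xi)=e_n(a)+d\log t\wedge\beta\in\Omega^n_V.$$

This holds at every height one prime, and $\Omega^n_R$ is free. So $e_n(\xi)\in\Omega^n_R\cap\nu_n(K)=\nu_n(R)$, and consequently
$$J_n=I^n(R)+J_{n+1}.$$

If $2^n>[K:K^2]$, every $n$-fold bilinear Pfister form over $K$ is isotropic, hence metabolic. So $J_n=0$ for large $n$. Descending induction now gives $J_n=I^n(R)$.

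*Step 2: The general case.* Write $R=\varinjlim R_i$ as in Section 6, and let $\xi\in J_n$. Then $\xi$ maps into $I^n(R[1/g])$ for some $g\ne0$. For large $i$, it therefore comes from a class in $W(R_i)\cap I^n(\operatorname{Frac}R_i)$. By Step 1, that class lies in $I^n(R_i)$. Hence $\xi\in I^n(R)$. ∎

## Appendix on Poincaré categories

We collect the results on $L$-theory used above. They originate in Ranicki's algebraic surgery [Ra80], and we state them in the form given in [C+I, C+II, C+III, CHN].

**(A1) Surgery and Lagrangians** [C+I, C+II]. Let $(\mathcal C,\mathcal Q)$ be a Poincaré category with duality $\mathbb D$. Let $(X,q)$ be a Poincaré object, and let $a\colon X\to Y$ have fibre $F$. Suppose that $q$ pulls back to zero along $\mathbb DY\to\mathbb DX\simeq X$. Then there are a cobordant Poincaré object $(X',q')$ and a fibre sequence $\mathbb DY\to F\to X'$, such that $q|_F\simeq q'|_F$.

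A Poincaré object is null-cobordant if and only if it has a Lagrangian. Objects with a Lagrangian are the Poincaré objects of the arrow category for the structure
$$(M\to X)\longmapsto\operatorname{fib}(\mathcal Q(X)\to\mathcal Q(M)).$$
The corresponding duality sends $M\to X$ to $\operatorname{fib}(\mathbb DX\to\mathbb DM)\to\mathbb DX$.

**(A2) Genuine symmetric forms** [C+I, C+III]. For any ring $A$, there is a fibre sequence
$$(DP\otimes_ADP)_{hC_2}\to Q(P)\to\hom_A(P,A^{tC_2}).$$
The homotopy groups of $A^{tC_2}$ are $A/2$ in even degrees and the $2$-torsion of $A$ in odd degrees. An element $r\in A$ acts on them as multiplication by $r^2$.

The structure $Q^g$ is the pull-back of $Q$ along $\tau_{\ge0}A^{tC_2}\to A^{tC_2}$. Placing a form in degree zero identifies $W(A)$ with the zeroth $L$-group of $Q^g$.

**(A3) Localization** [C+II, CHN]. Let $A$ be regular Noetherian of finite dimension, let $Z\subset\operatorname{Spec}A$ be closed, and let $f\in A$. There is a long exact sequence
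$$\cdots\to L_n(A;Z\cap V(f))\to L_n(A;Z)\to L_n(A[1/f];Z)\to L_{n-1}(A;Z\cap V(f))\to\cdots.$$
It is natural for Poincaré functors compatible with the supports and the localization.

**(A4) Dévissage** [CHN]. Let $A$ be regular local of dimension $c$, with maximal ideal $\mathfrak n$ and residue field $k$. Iterating the transfers $i_*$ along a regular system of parameters gives an isomorphism
$$L_{n+c}(k)\xrightarrow{\ \sim\ }L_n(A;\{\mathfrak n\}).$$
It is independent of the parameters if the forms over $k$ take values in $\operatorname{Ext}^c_A(k,A)$.

**(A5) Periodicity and fields** [C+I, C+III]. Shifting complexes gives a natural periodicity of period four on homotopy symmetric $L$-theory, and of period two when $2=0$. For a field $k$, we have $L_0(k)=W(k)$ and $L_n(k)=0$ for odd $n$. If $\operatorname{char}k\ne2$, we also have $L_2(k)=0$. For a discrete valuation ring with fraction field $K$ and residue field $k$, the boundary map $W(K)\to W(k)$ given by (A3) and (A4) is the second residue, up to sign.

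## References

[Ba01] P. Balmer, *Triangular Witt groups. Part II: From usual to derived*, Math. Z. 236 (2001).

[BGPW02] P. Balmer, S. Gille, I. Panin and C. Walter, *The Gersten conjecture for Witt groups in the equicharacteristic case*, Doc. Math. 7 (2002).

[BW02] P. Balmer and C. Walter, *A Gersten–Witt spectral sequence for regular schemes*, Ann. Sci. École Norm. Sup. 35 (2002).

[C+I], [C+II], [C+III] B. Calmès, E. Dotto, Y. Harpaz, F. Hebestreit, M. Land, K. Moi, D. Nardin, T. Nikolaus and W. Steimle, *Hermitian K-theory for stable ∞-categories I, II, III*, arXiv:2009.07223, 2009.07224, 2009.07225.

[CHN] B. Calmès, Y. Harpaz and D. Nardin, *A motivic spectrum representing hermitian K-theory*, arXiv:2402.14136.

[Če22] K. Česnavičius, *Grothendieck–Serre in the quasi-split unramified case*, Forum Math. Pi 10 (2022).

[CHK97] J.-L. Colliot-Thélène, R. Hoobler and B. Kahn, *The Bloch–Ogus–Gabber theorem*, Fields Inst. Commun. 16 (1997).

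[GH05] S. Gille and J. Hornbostel, *A zero theorem for the transfer of coherent Witt groups*, Math. Nachr. 278 (2005).

[GP] S. Gille and I. Panin, *On the Gersten conjecture for hermitian Witt groups*, Math. Ann.

[Ja18] J. Jacobson, *Cohomological invariants for quadratic forms over local rings*, Math. Ann. 370 (2018).

[Ka82] K. Kato, *Symmetric bilinear forms, quadratic forms and Milnor K-theory in characteristic two*, Invent. Math. 66 (1982).

[KM07] M. Kerz and S. Müller-Stach, *The Milnor–Chow homomorphism revisited*, K-Theory 38 (2007).

[Kn77] M. Knebusch, *Symmetric bilinear forms over algebraic varieties*, Queen's Papers in Pure and Appl. Math. 46 (1977).

[Ku69] E. Kunz, *Characterizations of regular local rings of characteristic p*, Amer. J. Math. 91 (1969).

[MH73] J. Milnor and D. Husemoller, *Symmetric bilinear forms*, Springer, 1973.

[Mo19] M. Morrow, *K-theory and logarithmic Hodge–Witt sheaves of formal schemes in characteristic p*, Ann. Sci. École Norm. Sup. 52 (2019).

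[Oj80] M. Ojanguren, *Quadratic forms over regular rings*, J. Indian Math. Soc. 44 (1980).

[OP99] M. Ojanguren and I. Panin, *A purity theorem for the Witt group*, Ann. Sci. École Norm. Sup. 32 (1999).

[Pa03] I. Panin, *The equicharacteristic case of the Gersten conjecture*, Proc. Steklov Inst. Math. 241 (2003).

[Pd82] W. Pardon, *A "Gersten conjecture" for Witt groups*, Lecture Notes in Math. 967, Springer, 1982.

[Po86] D. Popescu, *General Néron desingularization and approximation*, Nagoya Math. J. 104 (1986).

[Qu73] D. Quillen, *Higher algebraic K-theory I*, Lecture Notes in Math. 341, Springer, 1973.

[Ra80] A. Ranicki, *The algebraic theory of surgery I. Foundations*, Proc. London Math. Soc. 40 (1980).
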